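\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Ideals of group rings of topological full groups]{Two-sided ideals of group rings of Thompson's group $V$ and other topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be Thompson's group and $k$ be a commutative ring. We determine all two-sided ideals of the group ring $kV$: they correspond bijectively to the ascending sequences of ideals of $k$. Over a field, the nonzero proper ideals form a single chain, and they are the kernels of the maps $g\mapsto g^{\otimes n}$ into the tensor powers of the Leavitt algebra. The same description holds for the alternating full group of any minimal Hausdorff groupoid of germs on the Cantor set whose homology over $k$ vanishes. Over a field of characteristic zero, it suffices that the homology vanish above degree one.
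\end{abstract}

\maketitle

\noindent{\em Keywords:} group ring, two-sided ideal, Thompson's group, topological full group, Steinberg algebra, groupoid homology

\vskip 5pt
\noindent{\em 2020 Math. Subj. Class.:} 16S34, 16D25, 20C07, 20E32, 22A22

\section{Introduction}

Throughout, $k$ is a nonzero commutative ring with identity, and unadorned tensor products are taken over $k$. The word ideal means two-sided ideal. For a group $G$ and an ideal $\fa$ of $k$, we write $\fa G$ for the set of elements of the group ring $kG$ with coefficients in $\fa$. The symmetric and alternating groups on $[n]=\{1,\dots,n\}$ are $S_n$ and $\Alt(n)$.

Let $\cG$ be a minimal Hausdorff groupoid of germs on the Cantor set, and let $G=\mathsf A(\cG)$ be its alternating full group. This is an infinite simple group \cite{N}. Examples are Thompson's group $V$, Brin's groups $mV$ \cite{Br}, the simple block-diagonal limits of products of finite alternating groups, and the finitely generated simple amenable groups of \cite{JM}. The group $G$ lies in the unit group of the Steinberg algebra $L$ of $\cG$ \cite{St}, so there are homomorphisms
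$$\rho_n:kG\to L^{\otimes n},\qquad g\mapsto g^{\otimes n}\qquad(n\ge0).$$
For $G=V$, the algebra $L$ is the Leavitt algebra $L_k(1,2)$.

The study of ideals in group rings of simple groups goes back to I.~Kaplansky, who asked when the augmentation ideal is the only nonzero proper ideal. This question led to A.~E.~Zalesskii's programme of determining the ideal lattices for simple locally finite groups, see the introduction of \cite{LP1}. In characteristic zero, the ideals for the finitary symmetric group were found in \cite{FL}. Zalesskii \cite{Z} treated limits of alternating groups in characteristic zero. He showed that, outside the finitary case, the ideals form an infinite descending chain whenever there are more than three of them. F.~Leinen and O.~Puglisi \cite{LP1,LP2} determined the lattice for the groups of $1$-type that are limits of products of alternating groups, and related ideals to confined subgroups. All these results concern locally finite groups in characteristic zero, where the group algebra is a union of semisimple algebras.

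For general $\cG$, the confined subgroups of $\mathsf A(\cG)$ were classified by N.~Matte Bon \cite{MB}. The representation of the topological full group in $L$ and its $C^*$-algebraic versions were studied in \cite{ACGKY,BS}, and \cite{ACGKY} decides when it is injective. For finite symmetric groups, the kernel of the analogue of $\rho_n$ is known over every commutative ring \cite{BDM}.

This leaves the problem of finding all ideals of $kG$ when $G$ is not locally finite or $k$ is not a field of characteristic zero. We know of no solution in the literature for $V$ over any field. We solve the problem under a vanishing condition on the homology of $\cG$. The condition holds for $V$ and $mV$ over every $k$, and for the groups of \cite{JM} over fields of characteristic zero. It cannot simply be dropped (Remark \ref{rem:sharp}), and we do not determine the lattice when it fails.

The sections are organized in the following way. Section 2 contains the notation and the basic facts on full groups. In Section 3, we study the ideal $J_n$ generated by a product $(1-g_1)\cdots(1-g_n)$ with disjointly supported $g_i$, for arbitrary $\cG$. Section 4 is the core of the paper. There we use groupoid homology to prove that $\ker\rho_n=J_{n+1}$, see Theorem \ref{thm:kernel}. In Section 5, we show that every ideal of $kG$ is equal to $\sum_n\fa_nJ_n$ for a unique ascending sequence of ideals $\fa_n$ of $k$, see Theorem \ref{main}.

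The plan of first finding universal annihilating elements, and then passing to an algebra that contains the functions on the underlying space, is modelled on the differentiators and covers of Y.~Billig and V.~Futorny \cite{BF} for Lie algebras of vector fields. Other borrowed ideas are credited where they are used.

\section{Preliminaries}

This section fixes the setting and records the examples.

Let $X$ be the Cantor set. Let $\cG$ be a Hausdorff \'etale groupoid of germs of homeomorphisms between open subsets of $X$, with source and range maps $s$ and $r$. We identify $X$ with the set of trivial germs. We always assume that $\cG$ is {\it minimal}, i.e., all orbits are dense. In particular, every orbit meets every nonempty open set in infinitely many points.

A {\it bisection} is a compact open subset of $\cG$ on which $s$ and $r$ are injective. We also regard it as a homeomorphism between two clopen sets. The bisections with source and range $X$ form the {\it topological full group} $\mathsf F(\cG)$. A {\it $3$-cycle} is an element of $\mathsf F(\cG)$ of order three that cyclically permutes three disjoint nonempty clopen sets and fixes all other points. The union of the three sets is its {\it support}. Its restriction to an invariant clopen set, extended by the identity, is again a $3$-cycle or is trivial.

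The {\it alternating full group} $G=\mathsf A(\cG)$ is generated by all $3$-cycles. For a clopen set $U$, let $G_U$ be the subgroup generated by the $3$-cycles supported in $U$, and let $\omega_U$ be the augmentation ideal of $kG_U$. We have $gG_Ug^{-1}=G_{gU}$ for $g\in\mathsf F(\cG)$, and the subgroups attached to disjoint sets commute. By \cite[Theorem 1.1]{N}, the alternating full group of a minimal groupoid of germs on the Cantor set is simple. Hence $G_U=\mathsf A(\cG|_U)$ is an infinite simple group for $U\ne\varnothing$. In particular it is perfect, and so $\omega_U^2=\omega_U$.

A {\it box} in $X^n$ is a product of $n$ nonempty clopen sets. By compactness, every open cover of a box is refined by a partition into boxes that is a product of finite clopen partitions of the factors.

\begin{lemma}\label{lem:germs}
\begin{itemize}
\item[(1).] Let $\gamma_1,\dots,\gamma_m\in\cG$ be germs whose $2m$ sources and ranges are distinct and lie outside a finite set $Z$. Then there are $3$-cycles $t_i\ni\gamma_i$ whose supports are disjoint from each other and from $Z$.
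\item[(2).] Let $(\alpha_i)$ and $(\alpha_i')$ be finite families of germs with $s(\alpha_i)=s(\alpha_i')$. If the ranges within each family are distinct, then some $g\in G$ satisfies $g\alpha_i=\alpha_i'$ for all $i$.
\item[(3).] If $g\in G$ has trivial germs at all points of a finite set $Q$, then $g\in G_{X\setminus U}$ for some clopen $U\supseteq Q$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), choose germs $\gamma_i'$ with source $s(\gamma_i)$ such that the $3m$ points $s(\gamma_i),r(\gamma_i),r(\gamma_i')$ are distinct and lie outside $Z$. Extend $\gamma_i$ and $\gamma_i'$ to bisections with a common small source. They define $t_i$.

For (2), choose germs $v_i$ with source $s(\alpha_i)$ whose ranges are distinct and differ from all the given ranges. By (1), a product of $3$-cycles takes $(\alpha_i)$ to $(v_i)$, and another takes $(\alpha_i')$ to $(v_i)$.

For (3), let $\Gamma$ be the directed union of the groups $G_{X\setminus U}$ with $U\supseteq Q$. Write $g=t_m\cdots t_1$ with $3$-cycles $t_j$. Put $Q_0=Q$ and $Q_j=\la t_j\ra Q_{j-1}$, and fix a clopen set $Y\ne X$ containing the finite set $Q_m$. Let $t_j'$ and $t_j''$ be the restrictions of $t_j$ to $Y\cap t_jY\cap t_j^2Y$ and to its complement. Put $w_0=1$ and $w_j=t_j'\cdots t_1'$. Then $w_{j-1}Q\subseteq Q_j$, and the support of $t_j''$ misses $Q_j$. Hence
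$$t_jw_{j-1}=w_j\,(w_{j-1}^{-1}t_j''w_{j-1})\in w_j\Gamma .$$
So $g\in w\Gamma$ with $w=w_m\in G_Y$, and $w$ has trivial germs on $Q$.

Choose a clopen set $U$ with $Q\subseteq U\subseteq Y$ on which $w$ is the identity. By minimality, if $U$ is small enough, there is an involution $u\in\mathsf F(\cG)$ that exchanges $U$ with a subset of $X\setminus Y$ and fixes all other points. It commutes with $w$, so $w=uwu\in G_{uY}\subseteq G_{X\setminus U}$. Thus $g\in\Gamma$.
\end{proof}

For a locally compact totally disconnected Hausdorff space $Z$, let $C_c(Z)$ be the module of locally constant functions $Z\to k$ with compact support. It is a direct limit of free $k$-modules, hence flat. The {\it Steinberg algebra} is $L=C_c(\cG)$ with the convolution product. We identify a bisection with its characteristic function. Then $L$ is spanned by the bisections, and their product is composition.

We have $L^{\otimes n}=C_c(\cG^n)$ and $L^{\otimes0}=k$. For $z=\sum_gc_gg\in kG$,
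\begin{equation}\label{eq:values}
\rho_n(z)(\gamma_1,\dots,\gamma_n)=\sum_{g\,\ni\,\gamma_1,\dots,\gamma_n}c_g .
\end{equation}
Put $I_n=\ker\rho_n$. Then $I_0$ is the augmentation ideal. Summing (\ref{eq:values}) over all $\gamma_n$ with a fixed source shows that $I_n\subseteq I_{n-1}$.

Let $D=C_c(X)\subseteq L$, and let $s_*,r_*:L\to D$ be summation over the fibres of $s$ and $r$. Then $D$ is a right $L$-module by $d\cdot f=s_*(df)$ and a left $L$-module by $f\cdot d=r_*(fd)$. The map $s_*$ is right $L$-linear and $r_*$ is left $L$-linear.

Let $\cG^{(q)}$ be the space of composable $q$-tuples, with $\cG^{(0)}=X$. The {\it homology} $H_*(\cG,k)$ is that of the standard complex $C_\bullet=C_c(\cG^{(\bullet)})$, see \cite{Ma1,Li}. The bar construction
$$F_q=C_c(\cG^{(q+1)})=L\otimes_D\cdots\otimes_DL$$
is a flat resolution of the left $L$-module $D$, and $D\otimes_LF_\bullet=C_\bullet$. So $H_*(\cG,k)=\Tor_*^L(D,D)$. We will consider two conditions:
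\begin{itemize}
\item[(H1)] $H_q(\cG,k)=0$ for all $q\ge0$;
\item[(H2)] $k$ is a field of characteristic zero and $H_q(\cG,k)=0$ for all $q\ge2$.
\end{itemize}
Under (H1), $C_\bullet$ is an acyclic complex of flat modules in nonnegative degrees. It therefore stays acyclic after tensoring with any complex of $k$-modules. In particular, (H1) passes to every commutative $k$-algebra.

\begin{remark}\label{rem:examples}
The following homology groups are computed in \cite{Ma1,Ma2,Ma3}, see also \cite{Li}. In each case $\mathsf A(\cG)$ is the derived subgroup of $\mathsf F(\cG)$, see \cite[Section 4]{N}.
\begin{itemize}
\item[(1).] The groupoid of the one-sided shift on two letters is acyclic over $\Z$, and so are its Cartesian powers. Hence (H1) holds for $V$ and $mV$ over every $k$.
\item[(2).] For the Higman--Thompson group $V_{d,r}$, the only nonzero integral homology group of the groupoid is $H_0=\Z/(d-1)$. Hence (H1) holds if $d-1$ is invertible in $k$.
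\item[(3).] The groupoids of minimal homeomorphisms, minimal AF groupoids, and the groupoids of irreducible one-sided shifts of finite type have no homology above degree one. Hence (H2) holds over every field of characteristic zero.
\item[(4).] Let $G$ be the diagonal limit of the groups $\Alt(N_j)$, where $N_j$ properly divides $N_{j+1}$. The only nonzero integral homology group of the groupoid is $H_0=\bigcup_jN_j^{-1}\Z$. Hence (H1) holds if $k$ has prime characteristic $p$ and every power of $p$ divides some $N_j$.
\end{itemize}
\end{remark}

\section{Ideals generated by differences}

No homological condition is needed in this section.

A {\it difference of order $n$} is a product $(1-g_1)\cdots(1-g_n)$, where $1\ne g_i\in G_{U_i}$ and $U_1,\dots,U_n$ are disjoint clopen sets. Let $J_n$ be the ideal of $kG$ generated by all differences of order $n$. Then
$$J_0=kG,\qquad J_1=I_0,\qquad J_{n+1}\subseteq J_n .$$
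Since $(\omega_{U_1}\cdots\omega_{U_n})^2=\omega_{U_1}\cdots\omega_{U_n}$, we also have $J_n^2=J_n$.

The group $S_n$ acts on $L^{\otimes n}$ by permuting the factors. Put $N(f)=\sum_{\pi\in S_n}\pi(f)$.

\begin{lemma}\label{lem:diff}
\begin{itemize}
\item[(1).] For $c\in k$ and any difference $\delta$ of order $n$, the ideal generated by $c\delta$ is $cJ_n$.
\item[(2).] We have $J_{n+1}\subseteq I_n$. If $U_1,\dots,U_n$ are disjoint and $y_i\in\omega_{U_i}$, then
$$\rho_n(y_1\cdots y_n)=N\big(\rho_1(y_1)\otimes\cdots\otimes\rho_1(y_n)\big).$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $I$ be the ideal generated by $c\delta$, where $\delta=\prod_i(1-g_i)$ and $g_i\in G_{U_i}$. Fix $i$, and put $\delta'=\prod_{j\ne i}(1-g_j)$ and $W=X\setminus\bigcup_{j\ne i}U_j$. The group $G_W$ commutes with $\delta'$. Hence
$$\{h\in G_W\mid c(1-h)\delta'\in I\}$$
is a normal subgroup of $G_W$. It contains $g_i$, so it equals $G_W$. Thus, without leaving $I$, we may replace $(U_i,g_i)$ by any pair whose set is disjoint from the other $U_j$.

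Now take another difference of order $n$, with sets $U_i'$. Choose nonempty clopen sets $Y_i\subseteq U_i$ and $Y_i'\subseteq U_i'$, all $2n$ of them disjoint. Changing one set at a time, we pass from $(U_i)$ to $(Y_i)$, then to $(Y_i')$, and then to $(U_i')$. This proves (1).

For (2), let $g_1,\dots,g_m$ be disjointly supported, and write $g_i=1+u_i$ in $L$. Then $u_iu_j=0$ for $i\ne j$, so
$$\rho_n\Big(\prod_{i=1}^m(g_i-1)\Big)=\sum_{\sigma\subseteq[m]}(-1)^{m-|\sigma|}\Big(1+\sum_{i\in\sigma}u_i\Big)^{\otimes n}.$$
This is the sum of those tensor monomials of length $n$ in $1,u_1,\dots,u_m$ in which every $u_i$ occurs. Take $m=n+1$ and $m=n$.
\end{proof}

The next lemma is a linear form of the commutator arguments used for normal and confined subgroups, compare \cite{N,LM}.

\begin{lemma}\label{lem:comm}
Let $I$ be an ideal of $kG$, and let $z=\sum_{l=0}^mc_lg_l\in I$ with distinct $g_l\in G$. Then $c_lJ_m\subseteq I$ for every $l$.
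\end{lemma}

\begin{proof}
It suffices to treat $l=0$, and we may assume $g_0=1$. For $j\in[m]$, the points moved by $g_j$ form a nonempty open set. So we can choose points $x_j\ne g_jx_j$ successively such that the finite sets $\{g_0x_j,\dots,g_mx_j\}$ are pairwise disjoint. Choose clopen neighbourhoods $U_j$ of $x_j$ such that $g_jU_j\cap U_j=\varnothing$ and the sets $W_j=\bigcup_lg_lU_j$ are pairwise disjoint. Take $1\ne h_j\in G_{U_j}$, and put $h_{jl}=g_lh_jg_l^{-1}\in G_{W_j}$.

The maps $y\mapsto yh_j-h_{jj}y$ preserve $I$. Apply them to $z$ for $j=1,\dots,m$. Since the groups $G_{W_j}$ commute, the result is
$$\sum_{l=0}^mc_l\prod_{j=1}^m(h_{jl}-h_{jj})\,g_l=c_0\prod_{j=1}^m(h_j-h_{jj}).$$
After multiplication by $\prod_jh_j^{-1}$, this is $c_0$ times a difference of order $m$. Now use Lemma \ref{lem:diff} (1).
\end{proof}

\begin{lemma}\label{lem:value}
Let $I$ be an ideal of $kG$ and $\fa$ be an ideal of $k$ with $\fa J_{n+1}\subseteq I$. If $z\in I\cap\fa G$ and $c$ is a value of the function $\rho_n(z)$, then $cJ_n\subseteq I$.
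\end{lemma}

\begin{proof}
For $n=0$ we have $z-c\in\fa J_1$. So let $n\ge1$ and $c\ne0$. By (\ref{eq:values}), after multiplying $z$ on the left by a group element, we may assume that $c=\rho_n(z)(x_1,\dots,x_n)$ with $x_i\in X$.

The function $\rho_n(z)$ is locally constant, so we may move the $x_i$ slightly. We arrange that they are distinct and that, for every $g\in\supp z$, the following hold: $gx_i\ne x_j$ for $i\ne j$, and no $x_i$ lies on the boundary of the fixed point set of $g$. This is possible because these boundaries are closed and nowhere dense. Then, for each $g\in\supp z$ and each $i$, either the germ of $g$ at $x_i$ is trivial or $gx_i\notin\{x_1,\dots,x_n\}$.

By Lemma \ref{lem:germs} (3), there are disjoint clopen neighbourhoods $U_i$ of the $x_i$, with union $U$, such that each $g\in\supp z$ is of one of two kinds:
$$g\in G_{X\setminus U},\qquad\text{or}\qquad gU_i\cap U=\varnothing\ \text{ for some }i.$$
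The coefficients of the elements of the first kind add up to $c$. Let $y,y'\in\omega_{U_1}\cdots\omega_{U_n}$. For $g$ of the first kind, $y(g-1)y'\in J_{n+1}$. For $g$ of the second kind, $ygy'\in y\,\omega_{gU_i}\,kG\subseteq J_{n+1}$. Therefore
$$yzy'\in c\,yy'+\fa J_{n+1},$$
and so $c\,yy'\in I$. The products $yy'$ span $\omega_{U_1}\cdots\omega_{U_n}$, and Lemma \ref{lem:diff} (1) applies.
\end{proof}

The first step of the next proof is a version of the fact that null designs are spanned by products of differences, see \cite{GJ}.

\begin{lemma}\label{lem:ann}
For every $n\ge0$, we have $I_nJ_n+J_nI_n\subseteq J_{n+1}$.
\end{lemma}

\begin{proof}
The case $n=0$ is clear, so let $n\ge1$. The anti-automorphism $g\mapsto g^{-1}$ preserves all these ideals, so it suffices to treat $I_nJ_n$. Fix $z=\sum_gc_gg\in I_n$.

We first show that every finite set $Q\subseteq X$ has a clopen neighbourhood $U$ with
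\begin{equation}\label{eq:local}
z\in J_{n+1}+kG\,\omega_{X\setminus U}.
\end{equation}
Let $M\subseteq\bigotimes_{q\in Q}k[s^{-1}(q)]$ be the span of the tensors of germs with distinct ranges, and let $\iota\in M$ be the tensor of trivial germs. By Lemma \ref{lem:germs} (2) and (3), $M=kG\iota$, and the annihilator of $\iota$ is the union of the left ideals $kG\,\omega_{X\setminus U}$ with $U\supseteq Q$. So we have to show that $z\iota\in J_{n+1}M=J_{n+1}\iota$.

Let $g_q$ be the germ of $g$ at $q$. Choose germs $v_q$ with source $q$ whose ranges are distinct and lie outside $gQ$ for all $g\in\supp z$. Writing $g_q=(g_q-v_q)+v_q$, we get
$$z\iota=\sum_{\sigma\subseteq Q}\ \sum_gc_g\ \bigotimes_{q\in\sigma}(g_q-v_q)\otimes\bigotimes_{q\notin\sigma}v_q .$$
If $|\sigma|\le n$, the inner sum vanishes. Indeed, $\sum_gc_g\bigotimes_{q\in\tau}g_q=0$ for every $\tau\subseteq\sigma$, because $z\in I_{|\tau|}$. If $|\sigma|>n$, then by Lemma \ref{lem:germs} (1) the tensor belonging to $g$ equals
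$$\prod_{q\in\sigma}(1-t_q)\cdot\Big(\bigotimes_{q\in\sigma}g_q\otimes\bigotimes_{q\notin\sigma}v_q\Big)$$
for suitable disjointly supported $3$-cycles $t_q\ni v_qg_q^{-1}$. So it lies in $J_{n+1}M$. This proves (\ref{eq:local}).

Now let $t_1,\dots,t_n$ be any $3$-cycles with disjoint supports $Y_i\sqcup t_iY_i\sqcup t_i^2Y_i$, and put $\delta=\prod_i(1-t_i)$. For each $x\in\prod_iY_i$, apply (\ref{eq:local}) to $Q=\bigcup_i\la t_i\ra x_i$. By compactness, we can partition each $Y_i$ into finitely many clopen cells such that, for every choice of cells $Y_i'\subseteq Y_i$, the set $\bigcup_i\la t_i\ra Y_i'$ lies in some $U$ satisfying (\ref{eq:local}). Let $t_i'$ be the restriction of $t_i$ to $\la t_i\ra Y_i'$. Then
$$z\prod_i(1-t_i')\in J_{n+1}.$$
The identity $1-tt'=(1-t)+(1-t')-(1-t)(1-t')$ shows that $\delta$ is congruent modulo $J_{n+1}$ to the sum of the products $\prod_i(1-t_i')$ over all choices of cells. Hence $z\delta\in J_{n+1}$.

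Thus $I_n\delta\subseteq J_{n+1}$. Since $I_n$ is an ideal and $\delta$ generates $J_n$, the proof is complete.
\end{proof}

\section{Tensor powers of the Steinberg algebra}

Our aim in this section is the equality $I_n=J_{n+1}$. Fix $n\ge1$ and put $R=L^{\otimes n}$. For $\sigma\subseteq[n]$, write $\sigma^c=[n]\setminus\sigma$.

Regard $s_*:L\to D$ as a complex of right $L$-modules in degrees $0$ and $1$. Its $n$-th tensor power is a complex of right $R$-modules, with components
$$L^{\otimes\sigma}\otimes D^{\otimes\sigma^c}=C_c(\cG^\sigma\times X^{\sigma^c})$$
in degree $|\sigma^c|$. Let $P_\sigma$ be the submodule of functions supported on tuples $(\gamma_i)$ such that the points $r(\gamma_i)$, $i\in\sigma$, are distinct. The $P_\sigma$ form a subcomplex $P^\bullet$. Using $r_*$ and distinct sources, we obtain in the same way a complex $\bar P^\bullet$ of left $R$-modules, with components $\bar P_\tau$. The group $S_n$ acts on both complexes, with the usual signs. Put
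$$A=\ker(P^0\to P^1),\qquad B=\ker(\bar P^0\to\bar P^1).$$
Then $A$ is a right ideal and $B$ is a left ideal of $R$. Both are $S_n$-stable, and $\rho_n(G)A=A$, $B\rho_n(G)=B$.

\begin{lemma}\label{lem:exact}
\begin{itemize}
\item[(1).] The complexes $P^\bullet$ and $\bar P^\bullet$ are exact in positive degrees.
\item[(2).] $A$ is spanned by the tensors $\bigotimes_{i=1}^n(\alpha_i-\alpha_i')$, where $\alpha_i,\alpha_i'$ are bisections with $s(\alpha_i)=s(\alpha_i')$ and the $2n$ ranges are disjoint. The same holds for $B$, with sources and ranges exchanged.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry we only consider $P^\bullet$. The tensors in (2) clearly lie in $A$. Let $c\in P^p$ be a cocycle, and let $x\in X^n$. Only finitely many tuples in the support of $c$ have source $x$. Choose a clopen set $Y\ne X$ that contains the ranges of all their entries. If $W=\prod_iW_i$ is a small enough box around $x$, then:
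\begin{itemize}
\item all entries of all tuples in the support of $c\,1_W$ have their ranges in $Y$;
\item there are bisections $v_i$ with source $W_i$ whose ranges are disjoint from each other and from $Y$.
\end{itemize}
Both properties pass to smaller boxes, and the differential is right $R$-linear. So, after partitioning $X^n$, we may assume that $c=c\,1_W$ for such a box.

On the complex $L1_{W_i}\to D1_{W_i}$, consider the homotopy $h_i(d)=v_id$. The chain map $\phi_i=1-s_*h_i-h_is_*$ is zero in degree $1$. In degree $0$ it sends a bisection $\alpha$ to $\alpha-v_i1_{s(\alpha)}$. Let $h_i$ and $\phi_i$ act on the $i$-th tensor factor, with the usual sign for $h_i$. Put $c_0=c$ and $c_i=\phi_ic_{i-1}$. Then $c_{i-1}-c_i$ is the coboundary of $h_ic_{i-1}$. The range of $v_i$ is disjoint from $Y$ and from the ranges of $v_1,\dots,v_{i-1}$. Hence, by induction, $h_ic_{i-1}$ and $c_i$ lie in $P^\bullet$.

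If $p>0$, then $c_n=0$, so $c$ is a coboundary in $P^\bullet$. If $p=0$, then $c=c_n$. In this case write $c$ as a linear combination of tensors of bisections $\alpha_1\otimes\cdots\otimes\alpha_n$, with $s(\alpha_i)\subseteq W_i$ and with disjoint ranges contained in $Y$. The map $\phi_n\cdots\phi_1$ sends each of them to a tensor as in (2).
\end{proof}

Let $E=R\rtimes S_n$ be the skew group ring, in which $\pi f=\pi(f)\pi$. Then $A$ is a right $E$-module and $B$ is a left $E$-module, by $a\cdot\pi=\pi^{-1}(a)$ and $\pi\cdot b=\pi(b)$. For $a\in A$ and $b\in B$, define
$$\la a,b\ra=N(ab)\in R,\qquad (b,a)=\sum_{\pi\in S_n}b\,\pi(a)\,\pi\in E .$$
For $e\in E$ we have
\begin{equation}\label{eq:context}
\la ae,b\ra=\la a,eb\ra,\qquad (b,ae)=(b,a)e,\qquad \la a,b\ra\la a',b'\ra=\la a(b,a'),b'\ra .
\end{equation}
The first two identities are immediate for $e\in R$ and for $e\in S_n$. The third holds because $a(b,a')=\sum_\pi\pi^{-1}(ab)\,a'=\la a,b\ra a'$ and $\la a,b\ra$ is $S_n$-invariant. Let $\la A,B\ra$ be the span of all $\la a,b\ra$.

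\begin{lemma}\label{lem:image}
\begin{itemize}
\item[(1).] There are finitely many $a_j\in A$ and $b_j\in B$ with $\sum_j(b_j,a_j)=1$.
\item[(2).] There is $\epsilon\in J_n$ such that $\rho_n(\epsilon)$ is an idempotent and takes the value $1$.
\item[(3).] $\rho_n(J_n)=\la A,B\ra$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in X^n$. For a small box $W=\prod_iW_i$ around $x$, choose bisections $v_{i1},\dots,v_{i5}$ with source $W_i$ such that all $5n$ ranges are disjoint. For a smaller box, use their restrictions. Let $t_i$ and $t_i'$ be the $3$-cycles that act by left multiplication as
$$t_i:\ v_{i1}\mapsto v_{i2}\mapsto v_{i3}\mapsto v_{i1},\qquad t_i':\ v_{i1}\mapsto v_{i5}\mapsto v_{i4}\mapsto v_{i1}.$$
The elements $v_{ij}v_{il}^{-1}$ multiply as matrix units, so in $L$ we have
$$(1-t_i)(1-t_i')=(v_{i1}-v_{i2})(v_{i1}^{-1}-v_{i4}^{-1}).$$
Put
$$a_W=\bigotimes_i(v_{i1}-v_{i2})\in A,\qquad b_W=\bigotimes_i(v_{i1}^{-1}-v_{i4}^{-1})\in B,$$
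and $\epsilon_W=\prod_i(1-t_i)(1-t_i')\in J_n$. Then $b_Wa_W=1_W$, and $b_W\pi(a_W)=0$ for $\pi\ne1$. Together with Lemma \ref{lem:diff} (2), this gives
$$(b_W,a_W)=1_W,\qquad \rho_n(\epsilon_W)=\la a_W,b_W\ra .$$
Summing the first equality over a partition of $X^n$ into such boxes, we get (1). By (\ref{eq:context}), $\rho_n(\epsilon_W)$ is an idempotent. It takes the value $1$ on $\prod_ir(v_{i1})\subseteq X^n$. This proves (2).

The set $I=\rho_n^{-1}(\la A,B\ra)$ is an ideal of $kG$ that contains $J_{n+1}$ and $\epsilon_W$. By Lemma \ref{lem:value} with $\fa=k$, it contains $J_n$.

Conversely, let $a$ and $b$ be spanning tensors as in Lemma \ref{lem:exact} (2). Let $x\in X^n$ lie in the source box of $a$ and in the range box of $b$. By Lemma \ref{lem:germs} (2), there are $g,g'\in G$ such that
$$a\,1_W=\rho_n(g)\,a_W,\qquad 1_W\,b=b_W\,\rho_n(g')$$
for all boxes $W$ in some neighbourhood of $x$. Then $\la a1_W,1_Wb\ra=\rho_n(g\epsilon_Wg')$. By compactness, $\la a,b\ra$ is a finite sum of such elements. This proves (3).
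\end{proof}

The homological conditions enter in the following lemma.

\begin{lemma}\label{lem:inj}
Suppose that {\rm(H1)} or {\rm(H2)} holds. Then the map $A\otimes_EB\to R$, $a\otimes b\mapsto\la a,b\ra$, is injective.
\end{lemma}

\begin{proof}
We first compute $\Tor^R_*(P_\sigma,\bar P_\tau)$. Put $m=|\sigma^c\cap\tau^c|$. Resolve each left module $D$ by $F_\bullet$ and take the tensor product. All modules involved are flat over $k$, so
$$\Tor^R_*\big(L^{\otimes\sigma}\otimes D^{\otimes\sigma^c},\ L^{\otimes\tau}\otimes D^{\otimes\tau^c}\big)$$
is the homology of the complex
\begin{equation}\label{eq:kunneth}
L^{\otimes(\sigma\cap\tau)}\otimes D^{\otimes(\sigma\triangle\tau)}\otimes C_\bullet^{\otimes m},
\end{equation}
where $\triangle$ is the symmetric difference. Now $P_\sigma$ is the directed union of the direct summands $e(L^{\otimes\sigma}\otimes D^{\otimes\sigma^c})$, where $e\in D^{\otimes\sigma}$ runs over the characteristic functions of compact open sets of tuples of distinct points. The same holds for $\bar P_\tau$, with idempotents $e'\in D^{\otimes\tau}$ acting on the right. So $\Tor^R_*(P_\sigma,\bar P_\tau)$ is the union of the summands of the homology of (\ref{eq:kunneth}) cut out by the pairs $e,e'$.

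In particular, if $m=0$, the higher $\Tor$ groups vanish and
$$P_\sigma\otimes_R\bar P_\tau=C_c(Z_{\sigma\tau}).$$
Here $Z_{\sigma\tau}\subseteq\cG^{\sigma\cap\tau}\times X^{\sigma\triangle\tau}$ consists of the tuples $(\gamma_i)$ for which the $r(\gamma_i)$, $i\in\sigma$, are distinct and the $s(\gamma_i)$, $i\in\tau$, are distinct.

Let $T^\bullet$ be the total complex of $P^\bullet\otimes_R\bar P^\bullet$. By Lemma \ref{lem:exact} (1), $A$ and $B$ are quasi-isomorphic to the bounded complexes $P^\bullet$ and $\bar P^\bullet$. Hence there is a convergent spectral sequence
$$\mathcal E_1^{p,-q}=\bigoplus_{|\sigma^c|+|\tau^c|=p}\Tor^R_q(P_\sigma,\bar P_\tau)\ \Longrightarrow\ \Tor^R_{q-p}(A,B).$$
Its row $q=0$ is $T^\bullet$, and its edge map $\mu:A\otimes_RB\to T^0\subseteq R$ is multiplication.

The module $A\otimes_EB$ is the module of coinvariants $(A\otimes_RB)_{S_n}$. So the map in the lemma is the composite
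$$(A\otimes_RB)_{S_n}\xrightarrow{\ \bar\mu\ }(T^0)_{S_n}\xrightarrow{\ N\ }T^0 .$$
The group $S_n$ acts freely on the disjoint union of the spaces $Z_{\sigma\tau}$ with $\sigma\cup\tau=[n]$. Indeed, a permutation that fixes a point preserves $\sigma$ and $\tau$. It fixes each $i\in\sigma$ because the ranges are distinct, and each $i\in\tau$ because the sources are distinct. Therefore every invariant compact open subset of this union has arbitrarily fine clopen partitions whose cells are permuted freely. In particular, $T^0$ is a direct limit of free $kS_n$-modules, so $N$ is injective on $(T^0)_{S_n}$. It remains to show that $\bar\mu$ is injective.

{\it Case 1. {\rm(H1)} holds.} The complex (\ref{eq:kunneth}) is acyclic if $m>0$. So $\mathcal E_1^{p,-q}=0$ for $q>0$, and the spectral sequence gives an exact sequence
$$0\to A\otimes_RB\xrightarrow{\ \mu\ }T^0\to T^1\to\cdots\to T^{2n}\to0 .$$
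Only the pairs with $\sigma\cup\tau=[n]$ contribute to $T^p$, and $S_n$ acts on $T^p$, up to signs, through its action on the spaces $Z_{\sigma\tau}$. So each $T^p$ is a direct limit of free $kS_n$-modules, and $H_q(S_n,T^p)=0$ for $q>0$. By descending induction on $p$, the same vanishing holds for the image of $T^{p-1}\to T^p$. Hence $H_1(S_n,\operatorname{coker}\mu)=0$, and $\bar\mu$ is injective.

{\it Case 2. {\rm(H2)} holds.} By the K\"unneth formula, (\ref{eq:kunneth}) has no homology above degree $m$. We have $p=|\sigma^c|+|\tau^c|\ge2m$, so $p>m$ whenever $p>0$. Thus $\mathcal E_1^{p,-p}=0$ for $p>0$, and $\mu$ is injective. Taking $S_n$-coinvariants is exact in characteristic zero, so $\bar\mu$ is injective.
\end{proof}

The calculation in the next proof is a standard one in the Morita theory of rings without identity, compare \cite{Q}.

\begin{theorem}\label{thm:kernel}
Suppose that {\rm(H1)} or {\rm(H2)} holds. Then $\ker\rho_n=J_{n+1}$ for every $n\ge0$.
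\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=0$ being clear. Let $n\ge1$. Then $I_n\subseteq I_{n-1}=J_n$. Put $\bar J=J_n/J_{n+1}$. By Lemma \ref{lem:image} (3), $\rho_n$ induces a surjective ring homomorphism $\bar\rho:\bar J\to\la A,B\ra$. Its kernel is $I_n/J_{n+1}$, and we must show that this is zero.

By Lemma \ref{lem:ann}, the kernel annihilates $\bar J$ on both sides. So for $u,u'\in\la A,B\ra$ we may define $u*u'\in\bar J$ as the product of any preimages of $u$ and $u'$. This operation is bilinear and satisfies $(uu')*u''=u*(u'u'')$. Its values span $\bar J$, because $J_n^2=J_n$.

Take $a_j,b_j$ as in Lemma \ref{lem:image} (1), and put
$$\Theta(a,b)=\sum_j\la a,b_j\ra*\la a_j,b\ra\qquad(a\in A,\ b\in B).$$
By (\ref{eq:context}), $\sum_j\la a,b_j\ra\la a_j,b\ra=\la a,b\ra$ for all $a,b$. Hence $\bar\rho\,\Theta(a,b)=\la a,b\ra$, and
\begin{equation}\label{eq:theta}
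\begin{split}
\la a,b'\ra*\la a',b\ra&=\sum_j\la a,b'\ra*\big(\la a',b_j\ra\la a_j,b\ra\big)\\
&=\sum_j\la a(b',a'),b_j\ra*\la a_j,b\ra=\Theta\big(a(b',a'),b\big).
\end{split}
\end{equation}
So the values of $\Theta$ span $\bar J$. For $e\in E$, the identities (\ref{eq:context}) and (\ref{eq:theta}) give
$$\Theta(a,eb)=\sum_j\la a,b_j\ra*\la a_je,b\ra=\sum_j\Theta\big(a(b_j,a_j)e,b\big)=\Theta(ae,b).$$
Thus $\Theta$ induces a surjection $A\otimes_EB\to\bar J$. Its composite with $\bar\rho$ is injective by Lemma \ref{lem:inj}. Therefore $\bar\rho$ is injective.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:kernel} fails for some locally finite groups in characteristic two. Let $X=\{0,1,2\}^{\mathbb N}$, and let $\cG$ be the groupoid of tail equivalence. Then $G=\bigcup_j\Alt(3^j)$, where $\Alt(3^j)$ permutes the prefixes of length $j$, and $L=\bigcup_jM_{3^j}(k)$. We count inversions, as in \cite{MN}.

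Order the words of length $j$ lexicographically. For $g\in\Alt(3^j)$, let $f(g)$ be its number of inversions modulo $4$. Passing from $j$ to $j+1$ multiplies the number of inversions by $9$. So $f$ is well defined on $G$, and it extends to an additive map $\Z G\to2\Z/4\Z$. The number of inversions is an integral linear function of the matrix $g\otimes g$. Hence $f$ vanishes on $J_3\subseteq\ker\rho_2$ over $\Z$. It also vanishes on $2\Z G$, so it factors through $\F_2G/J_3$.

Let $\mathrm{PSL}_2(5)\subseteq\Alt(9)$ act doubly transitively on the first six words of length two and fix the other three. Let $z$ be the sum of its $60$ elements. The pointwise stabilizer of at most two words has order $60$, $10$ or $2$. Hence $z\in I_2$ over $\F_2$. Each of the $15$ pairs of moved words is inverted by exactly $30$ elements, so $f(z)=450\equiv2\pmod4$. Thus $I_2\ne J_3$ in $\F_2G$. Since $J_2\not\subseteq I_2$, the ideal $I_2$ differs from every $J_n$.
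\end{remark}

\section{Main result}

We can now describe all ideals of $kG$. For coefficient rings other than fields, we need a relative form of Theorem \ref{thm:kernel}.

\begin{lemma}\label{lem:relative}
Suppose that {\rm(H1)} or {\rm(H2)} holds. Let $\fa\subseteq\fa'$ be ideals of $k$, and let $z\in\fa'G$. If all values of $\rho_n(z)$ lie in $\fa$, then $z\in\fa'J_{n+1}+\fa G$.
\end{lemma}

\begin{proof}
If $k$ is a field, this is either trivial or the statement of Theorem \ref{thm:kernel}. So assume (H1). Put $M=\fa'/\fa$, and let $k'=k\oplus M$ be the $k$-algebra with $M^2=0$. It satisfies (H1). The image $\bar z$ of $z$ in $MG\subseteq k'G$ is killed by $\rho_n$. By Theorem \ref{thm:kernel} over $k'$, we have $\bar z\in J_{n+1}\oplus MJ_{n+1}$. Hence $\bar z\in MJ_{n+1}$, as required.
\end{proof}

\begin{theorem}\label{main}
Let $\cG$ be a minimal Hausdorff groupoid of germs on the Cantor set, and let $G=\mathsf A(\cG)$. Suppose that {\rm(H1)} or {\rm(H2)} holds.
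\begin{itemize}
\item[(1).] The map
$$(\fa_0\subseteq\fa_1\subseteq\fa_2\subseteq\cdots)\ \longmapsto\ I=\sum_{n\ge0}\fa_nJ_n$$
is an order isomorphism from the ascending sequences of ideals of $k$ onto the ideals of $kG$. The ideal $\fa_n$ is the set of values of the functions $\rho_n(z)$, $z\in I$.
\item[(2).] The ring $kG$ satisfies the ascending chain condition on ideals if and only if $k$ is noetherian.
\item[(3).] If $k$ is a field, then the nonzero ideals of $kG$ are exactly
$$kG\supsetneq\ker\rho_0\supsetneq\ker\rho_1\supsetneq\ker\rho_2\supsetneq\cdots .$$
Each $\ker\rho_n$ is idempotent and primitive, and it is generated by any one difference of order $n+1$.
\end{itemize}
In particular, these statements hold for Thompson's group $V$ and Brin's groups $mV$ over every commutative ring, and in all the other cases of Remark \ref{rem:examples}.
\end{theorem}

\begin{proof}
Let $I$ be an ideal of $kG$. The ideals $\fa_n=\{c\in k\mid cJ_n\subseteq I\}$ form an ascending sequence. Put $I'=\sum_n\fa_nJ_n\subseteq I$. By Lemma \ref{lem:comm}, every element of $I$ lies in some $\fa_nG$. So, to prove that $I=I'$, it suffices to show that
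$$I\cap\fa_nG\subseteq I'\qquad\text{for all }n\ge0.$$
This is clear for $n=0$. Assume it for $n$, and let $z\in I\cap\fa_{n+1}G$. By Lemma \ref{lem:value}, all values of $\rho_n(z)$ lie in $\fa_n$. By Lemma \ref{lem:relative}, $z=z'+z''$ with $z'\in\fa_{n+1}J_{n+1}\subseteq I'$ and $z''\in\fa_nG$. Then $z''\in I\cap\fa_nG\subseteq I'$. So the map in (1) is surjective.

Conversely, let $(\fa_n)$ be any ascending sequence, and let $I=\sum_j\fa_jJ_j$. The map $\rho_n$ kills $J_j$ for $j>n$. So the functions in $\rho_n(I)$ take values in $\fa_n$. Every element of $\fa_n$ occurs as a value. This is clear for $n=0$, and it follows from Lemma \ref{lem:image} (2) for $n\ge1$. Hence $I$ determines the sequence, and both directions of the correspondence preserve inclusions. This proves (1).

If $k$ is noetherian, every sequence $(\fa_n)$ is eventually constant and consists of finitely generated ideals. By (1) and Lemma \ref{lem:diff} (1), every ideal of $kG$ is then finitely generated. The converse in (2) holds because $k$ is a quotient of $kG$.

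Finally, let $k$ be a field. By (1), the nonzero ideals of $kG$ are the $J_n$, and they are distinct. By Theorem \ref{thm:kernel}, $\ker\rho_n=J_{n+1}$. This ideal is idempotent, and by Lemma \ref{lem:diff} (1) any difference of order $n+1$ generates it.

It remains to prove primitivity. The ideal $J_1$ is the annihilator of the trivial module. For $n\ge1$, the element $\epsilon\in J_n$ of Lemma \ref{lem:image} (2) gives a nonzero idempotent of $kG/\ker\rho_n$. It is not in the Jacobson radical, so it acts nontrivially on some simple module over this ring. The annihilator of that module in $kG$ contains $J_{n+1}$ but not $J_n$. Hence it equals $J_{n+1}$.
\end{proof}

\end{document}
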